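\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\cA{\mathcal A}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cZ{\mathcal Z}

\title{Prescribing consecutive Hecke eigenvalues\\ of primitive forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that Ramanujan's function $\tau$ has no zero in $[1,k/2]$. Bilu, Deshouillers, Gun and Luca proved that the moduli of $k$ consecutive values of $\tau$ then occur in every order. We prove that the vectors $m^{-11/2}(\tau(m+1),\ldots,\tau(m+k))$ are dense in $\R^k$. We also prove that every choice of signs, combined with every ordering of the moduli, occurs for a set of $m$ of positive lower density. Both results extend to non-CM primitive forms of any level, to their real linear combinations, and to general shifts. This settles a conjecture stated by Klurman and Mangerel, who proved it for $k\le3$.
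\end{abstract}

\section{Introduction}

In this article \textsl{primitive form} stands for a normalized holomorphic newform of even weight, trivial character and arbitrary level. We call a cusp form \textsl{CM-free} if it is a real linear combination of forms $f(dz)$, where the $d$ are positive integers and the $f$ are primitive forms of one weight without complex multiplication. For square-free $N$, every cusp form for $\Gamma_0(N)$ with real coefficients is CM-free; see \cite{AL} and \cite[Remark~1.5]{BDGL}. For a cusp form $F$ of weight $\kappa$ we write
$$
F(z)=\sum_{n\ge1}a_F(n)\exp(2\pi inz),\qquad \lambda_F(n)=a_F(n)/n^{(\kappa-1)/2}.
$$
The basic example is the form $\Delta$ of weight $12$ and level $1$, with $a_\Delta=\tau$.

Let $f_1,\ldots,f_k$ be primitive forms of square-free levels, and let $\nu_1,\ldots,\nu_k$ be distinct positive integers with $a_{f_i}(\nu_i)\ne0$. Bilu, Deshouillers, Gun and Luca \cite[Theorem~1.2]{BDGL} proved that
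\begin{equation}\label{eold}
0<|\lambda_{f_1}(m+\nu_1)|<\cdots<|\lambda_{f_k}(m+\nu_k)|
\end{equation}
for infinitely many $m$, and indeed for $\gg x/(\log x)^k$ integers $m\le x$. Klurman and Mangerel \cite{KM} showed, under some further local hypotheses, that each ordering of the moduli has relative density $1/k!$ on the set where the coefficients do not vanish.

Less is known about the values themselves. Conjecture~1.2 of \cite{KM} asserts that if all $\tau(\nu_i)\ne0$, then
\begin{equation}\label{econj}
\tau(m+\nu_1)<\cdots<\tau(m+\nu_k)
\end{equation}
holds, with non-zero terms, for infinitely many $m$. This is proved in \cite{KM} for $k\le3$, with positive upper density. For larger $k$ it is deduced there from Elliott's conjecture. The cases of the latter established in \cite{Ta,TT,OA} do not include the correlation of four signs of $\tau$.

One may ask for much more than an ordering, namely that each of the $k$ values be close to a given number. Results of this kind are classical for functions like $\varphi(n)/n$, which hardly depend on the large prime factors of $n$; see \cite{ES,AFZ1}. They are also known for a single Hecke eigenvalue \cite{AFZ2} and for pairs of unimodular multiplicative functions \cite{KMo,Tar}. We obtain such a result for any number of Hecke eigenvalues. Throughout, $k\ge2$.

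\begin{theorem}\label{thtau}
Assume that $\tau(n)\ne0$ for $1\le n\le k/2$. Then the vectors
$$
m^{-11/2}\bigl(\tau(m+1),\ldots,\tau(m+k)\bigr)\qquad(m=1,2,\ldots)
$$
are dense in $\R^k$. Moreover, for each permutation $\sigma$ of $\{1,\ldots,k\}$, the integers $m$ with
$$
0<\tau(m+\sigma(1))<\cdots<\tau(m+\sigma(k))
$$
form a set of positive lower density.
\end{theorem}

The hypothesis is that of \cite[Theorem~1.1]{BDGL}, and it is necessary. It holds for $k\le10^{21}$ by \cite{ZY}, and for all $k$ under Lehmer's conjecture.

Here is the main result of the article.

\begin{theorem}\label{thmain}
Let $F_1,\ldots,F_k$ be CM-free cusp forms of arbitrary weights and levels, and let $\nu_1,\ldots,\nu_k$ be distinct positive integers with
\begin{equation}\label{ehyp}
a_{F_i}(\nu_i)\ne0\qquad(1\le i\le k).
\end{equation}
Then the vectors $\bigl(\lambda_{F_1}(m+\nu_1),\ldots,\lambda_{F_k}(m+\nu_k)\bigr)$, $m\ge1$, are dense in $\R^k$.

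More precisely, for each $\eps\in(0,1)$ there is $C>0$, depending only on $\eps$, the forms and the shifts, with the following property. Let $Y\ge16$, let $y_1,\ldots,y_k$ be real numbers with $1/Y\le|y_i|\le Y$, and let $x\ge Y^{C\log\log Y}$. Then
\begin{equation}\label{eapprox}
|\lambda_{F_i}(m+\nu_i)-y_i|<\eps|y_i|\qquad(1\le i\le k)
\end{equation}
holds for at least $x\,(Y^{\log\log Y}\log x)^{-C}$ positive integers $m\le x$.
\end{theorem}

Since the shifts may be translated, the first assertion is a dichotomy: either all the vectors lie in the coordinate hyperplanes, or they are dense.

The range of $x$ is best possible, apart from the value of $C$. Indeed, Deligne's bound gives $|\lambda_F(n)|\le\exp(O(\log n/\log\log n))$ for large $n$. So a value of size $Y$ cannot occur before $Y^{c\log\log Y}$, for some $c>0$ and all large $Y$. At this end of the range, the theorem extends Ram Murty's $\Omega$-theorem \cite{Mu} to $k$ shifts at once, with prescribed signs and ratios.

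If only the signs and the ordering are prescribed, we get a positive proportion of the integers.

\begin{theorem}\label{thsigns}
Let the $F_i$ and $\nu_i$ be as in Theorem~\ref{thmain}, let $\epsilon_1,\ldots,\epsilon_k\in\{\pm1\}$ and let $R\ge1$. Then the integers $m$ satisfying
\begin{equation}\label{esigns}
\begin{aligned}
\epsilon_i\lambda_{F_i}(m+\nu_i)&>0&&(1\le i\le k),\\
|\lambda_{F_{i+1}}(m+\nu_{i+1})|&>R\,|\lambda_{F_i}(m+\nu_i)|&&(1\le i<k)
\end{aligned}
\end{equation}
form a set of positive lower density.
\end{theorem}

For equal weights the same holds with $a_{F_i}$ in place of $\lambda_{F_i}$: double $R$ and discard finitely many $m$. In particular, the conjecture on \eqref{econj} is true for every $k$.

For one primitive form and consecutive integers there is an explicit criterion. It extends \cite[Theorem~1.4]{BDGL}.

\begin{theorem}\label{thcrit}
For a non-CM primitive form $f$ of level $N$, the following are equivalent.
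\begin{enumerate}
\item[(A)] We have $a_f(n)\ne0$ for $1\le n\le k/2$, and $p^2\nmid N$ for all primes $p\le k$.
\item[(B)] Some $k$ consecutive coefficients of $f$ are non-zero.
\item[(C)] The vectors $(\lambda_f(m+1),\ldots,\lambda_f(m+k))$ are dense in $\R^k$.
\item[(D)] For all signs $\epsilon_i$ and every permutation $\sigma$, the inequalities
$$
0<\epsilon_1a_f(m+\sigma(1))<\cdots<\epsilon_ka_f(m+\sigma(k))
$$
hold on a set of positive lower density.
\end{enumerate}
\end{theorem}

Theorem~\ref{thtau} follows from the case $f=\Delta$, since $(m+i)/m\to1$.

\begin{remark}
Three things are not proved here.

First, we do not compute the density in Theorem~\ref{thsigns}. For primitive forms one expects the relative density $1/(2^kk!)$.

Second, our exponent of $\log x$ in Theorem~\ref{thmain} is large and depends on $\eps$. Some power of $\log x$ must be lost: \eqref{estlog} below and the standard upper bound for non-negative multiplicative functions give $\sum_{n\le x}|\lambda_F(n)|\ll x(\log x)^{8/(3\pi)-1}$ for CM-free $F$.

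Third, we do not treat CM forms or Maass forms. The CM form of weight $2$ and level $32$ is supported on the odd sums of two squares, so for this form even \eqref{eold} contains a case of the $k$-tuples conjecture for sums of two squares (see \cite{FKR}). For Maass forms we lack the Sato--Tate law.
\end{remark}

Let us describe the method. In \cite{BDGL}, congruences fix the small prime factors of the $m+\nu_i$, and a sieve confines the contribution of the large ones to a bounded range. We use both ideas. The sign and the exact size of that contribution remain unknown, and we make no attempt to control them. Instead we construct many candidates $m_e$ at once, one for each point $e$ of the grid $\{1,\ldots,M\}^k$. The unknown factor of $m_e+\nu_i$ depends only on the row through $e$ in direction $i$. There are thus $M^k$ candidates, but only $kM^{k-1}$ unknowns. Because $\lambda_f$ is not completely multiplicative, the known factors can be adjusted independently at each point. If we adjust them at random, then some candidate succeeds \emph{whatever} the values of the unknowns.

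The use of many related linear forms, followed by a pigeonhole argument, goes back to the work of Spiro and Heath-Brown on equal values of the divisor function; see \cite{HB}. The parametrization of the grid is the usual one from the hypergraph proofs of Szemer\'edi's theorem. The random choice is a first moment argument of the kind used by Bernshteyn \cite{Be} for correspondence colourings.

Section~\ref{shecke} collects what we need about Hecke eigenvalues. Sections~\ref{ssieve} and~\ref{stypical} study their size along linear forms, at almost primes and at typical integers respectively. The grid is built in Section~\ref{sgrid}, and the theorems are deduced in Sections~\ref{sproof} and~\ref{scrit}.

\subsection{Conventions}

The letter $p$ is reserved for primes. A \textsl{linear form} is a polynomial $at+b$ with positive integers $a,b$. Let $\Sigma$ be a finite set of primes. A finite family $(L_r)$ of linear forms is \textsl{$\Sigma$-regular} if
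\begin{itemize}
\item no $L_r$ has a root modulo a prime of $\Sigma$;
\item modulo any $p\notin\Sigma$, each $L_r$ has exactly one root, and these roots are distinct.
\end{itemize}

\section{Hecke eigenvalues of primitive forms}\label{shecke}

Let $f$ be a primitive form of weight $\kappa$ and level $N$. The function $\lambda_f$ is real and multiplicative, and the $a_f(n)$ generate a number field. If $p\mid N$, then $a_f(p^\ell)=a_f(p)^\ell$, and $a_f(p)=0$ exactly when $p^2\mid N$; see \cite{AL}. Deligne \cite{De} proved that $|\lambda_f(p)|\le2$. For $p\nmid N$ write $\lambda_f(p)=2\cos\theta_p$ with $\theta_p\in[0,\pi]$. Then
\begin{equation}\label{esin}
\lambda_f(p^\ell)=\frac{\sin(\ell+1)\theta_p}{\sin\theta_p},
\end{equation}
interpreted by continuity if $\theta_p\in\{0,\pi\}$.

Let $\mu$ be the measure $\pi^{-1}\sqrt{1-u^2/4}\,du$ on $[-2,2]$. We use the Sato--Tate theorem \cite{BGHT} in the quantitative form due to Thorner \cite[Theorem~1.1]{Th}. It implies that for non-CM $f$, uniformly in intervals $I\subset[-2,2]$,
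$$
\#\{p\le x:\lambda_f(p)\in I\}=\bigl(\mu(I)+O_f((\log x)^{-1/3})\bigr)\pi(x).
$$
By partial summation, for $2\le w\le x$,
\begin{equation}\label{estlog}
\sum_{\substack{w<p\le x\\ \lambda_f(p)\in I}}\frac1p=\mu(I)\sum_{w<p\le x}\frac1p+O_f\bigl((\log w)^{-1/3}\bigr).
\end{equation}
In particular, $\sum_{\lambda_f(p)=0}1/p$ converges.

Call $f$ and $g$ \textsl{equivalent} if, for some Dirichlet character $\chi$, not necessarily primitive, $\lambda_f(n)=\chi(n)\lambda_g(n)$ whenever $\chi(n)\ne0$. For inequivalent non-CM primitive forms and fixed intervals $I,J$ one has (\cite{Wo}, \cite[Theorem~1.2]{Th})
\begin{equation}\label{ejoint}
\#\{p\le x:\lambda_f(p)\in I,\ \lambda_g(p)\in J\}=\bigl(\mu(I)\mu(J)+o(1)\bigr)\pi(x).
\end{equation}
This is needed only when the $F_i$ are not primitive forms.

The first lemma expresses the failure of complete multiplicativity.

\begin{lemma}\label{lratio}
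For all but finitely many $p$ with $\lambda_f(p)\ne0$, no $\lambda_f(p^\ell)$ vanishes and the quotients $\lambda_f(p^\ell)/\lambda_f(p^{\ell+1})$, $\ell\ge1$, are dense in $\R$.
\end{lemma}

\begin{proof}
We first recall why $\theta_p/\pi$ is irrational, with finitely many exceptions (compare \cite[Proposition~2.2]{BDGL}). Suppose that $p\nmid N$, $\lambda_f(p)\ne0$ and $\theta_p/\pi\in\Q$. The root of unity $\zeta=\exp(2i\theta_p)$ satisfies $\zeta+\zeta^{-1}+2=a_f(p)^2/p^{\kappa-1}$, so its degree is bounded. Hence $\lambda_f(p)$ lies in a finite set of algebraic numbers. Then $\sqrt p=a_f(p)p^{1-\kappa/2}/\lambda_f(p)$ lies in a fixed number field, which leaves finitely many $p$.

If $\theta_p/\pi\notin\Q$, then \eqref{esin} shows that $\lambda_f(p^\ell)\ne0$ and
$$
\frac{\lambda_f(p^\ell)}{\lambda_f(p^{\ell+1})}=\cos\theta_p-\sin\theta_p\cot\bigl((\ell+2)\theta_p\bigr).
$$
The numbers $(\ell+2)\theta_p$ are dense modulo $\pi$, and the lemma follows.
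\end{proof}

\begin{lemma}\label{lreduce}
Let $F$ be CM-free and $a_F(\nu)\ne0$. There exist a positive integer $W_0$, a non-empty finite set $\cG$ of pairwise inequivalent non-CM primitive forms, and non-zero real numbers $\gamma_g$, such that
$$
\lambda_F(\nu n)=\sum_{g\in\cG}\gamma_g\lambda_g(n)\qquad(n\equiv1\bmod W_0).
$$
\end{lemma}

\begin{proof}
If $n$ is coprime to $\nu d$, the coefficient of $f(dz)$ at $\nu n$ is $a_f(n)$ times its coefficient at $\nu$. So for $n$ coprime to a suitable integer, $\lambda_F(\nu n)$ is a fixed real linear combination of the $\lambda_f(n)$. For a suitable $W_0$ and $n\equiv1\bmod W_0$, equivalent forms in this combination have the same value at $n$. Collect their terms and drop those with coefficient zero. Taking $n=1$ shows that some term remains.
\end{proof}

\begin{lemma}\label{lscale}
Let $\cG$ be a finite set of pairwise inequivalent non-CM primitive forms, let $f\in\cG$, and let $X$ be large in terms of $\cG$. Let $1/X\le u\le X$, and let at most $(\log X)^{3/2}$ primes be forbidden. Then there is a product $U$ of $O_{\cG}(\log X)$ distinct primes, none forbidden and none exceeding $(\log X)^2$, such that
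$$
u/4\le|\lambda_f(U)|\le u,\qquad |\lambda_g(U)|\le1/X\quad(g\in\cG,\ g\ne f).
$$
\end{lemma}

\begin{proof}
Put $s=\#\cG$ and let $n$ be the least integer with $2^n\ge X^3$. Each kind of prime used below has positive relative density, by the Sato--Tate theorem and \eqref{ejoint}. There are therefore $\gg(\log X)^2/\log\log X$ primes of each kind up to $(\log X)^2$, and we may take all our primes distinct and not forbidden.

Take $n$ primes with $|\lambda_f(p)|\ge3/2$. For each $g\ne f$, take $n$ further primes with $|\lambda_f(p)|\ge3/2$ and $|\lambda_g(p)|\le4^{-s}$. The product $U_0$ of these $sn$ primes satisfies
$$
X<|\lambda_f(U_0)|\le2^{sn},\qquad|\lambda_g(U_0)|\le2^{-(s+1)n}\quad(g\ne f).
$$
Now append primes with $1/4\le|\lambda_f(p)|\le1/2$, stopping at the first product $U$ with $|\lambda_f(U)|\le u$. Then $|\lambda_f(U)|\ge u/4$. The number $j$ of primes appended satisfies $2^j\le2^{sn+1}X$. Hence $j\ll\log X$, and $|\lambda_g(U)|\le2^{1-n}X\le1/X$ for $g\ne f$.
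\end{proof}

\section{Sieving}\label{ssieve}

The next theorem bounds the eigenvalues along $K$ linear forms. What matters is that the bound grows very slowly with $K$.

\begin{theorem}\label{thsieve}
Let $\cG$ be a finite set of non-CM primitive forms and let $\delta>0$. For every sufficiently large $K$ there exist $w_0$ and $T_0$ with the following property. Let $T\ge T_0$ be an integer. Let $\Sigma$ contain all primes up to $w_0$ and none above $(\log T)^2$. Let $(L_r)$ be a $\Sigma$-regular family of $K$ linear forms with $L_r(T)\le T^{1+1/K}$.

Then there is a set $\Omega\subset\{1,\ldots,T\}$ with $\#\Omega\ge T(\log T)^{-K}$ such that, for each $r$, all but at most $\delta\,\#\Omega$ elements $t\in\Omega$ satisfy
\begin{equation}\label{egood}
\exp\bigl(-(\log K)^3\bigr)\le|\lambda_g(L_r(t))|\le\exp\bigl((\log K)^3\bigr)\qquad(g\in\cG).
\end{equation}
\end{theorem}

In the proof, implied constants depend at most on $\cG$, and $T$ is large in terms of $K$ and $\cG$.

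\subsection{Removing small prime factors}

We use the Fundamental Lemma in the following form \cite[Lemma~6.8 and Theorem~6.9]{FI}. Let $P$ be a product of distinct primes below $z$. Suppose that for each $d\mid P$ a finite sequence of integers has $h(d)X+\mathrm{err}(d)$ terms divisible by $d$, where $h$ is multiplicative, $0\le h(p)<1$, and
\begin{equation}\label{edim}
\prod_{\substack{a\le p<b\\ p\mid P}}(1-h(p))^{-1}\le2\Bigl(\frac{\log b}{\log a}\Bigr)^K\qquad(2\le a<b).
\end{equation}
Put $V=\prod_{p\mid P}(1-h(p))$, and let $D=z^s$ with $s\ge9K+1$. Then the number of terms coprime to $P$ differs from $XV$ by at most
$$
2^{10}\exp(9K-s)XV+\sum_{d\mid P,\ d\le D}|\mathrm{err}(d)|.
$$

We take $h(p)=K/p$ and
$$
z=T^{1/K^3},\qquad D=T^{1/K},\qquad H=T/D^2,\qquad P=\prod_{p<z,\ p\notin\Sigma}p,
$$
so that $s=K^2$. By Mertens' theorem, \eqref{edim} holds if $w_0$ is large in terms of $K$. It gives $V\ge\frac12(\log z)^{-K}$. Note also that all primes of $\Sigma$ are below $z$.

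Let $\Omega$ be the set of $t\in\{1,\ldots,T\}$ for which no $L_r(t)$ has a prime factor below $z$. Fix $r$, and let $q$ be either $1$ or a prime in $[z,H]$. We sift the values of the product of the $K$ forms, over those $t\le T$ with $q\mid L_r(t)$. By regularity we may take $X=T/q$, and $|\mathrm{err}(d)|\le K^{\omega(d)}$, where $\omega(d)$ counts the prime factors of $d$. These errors add up to at most $D(1+\log D)^K$, which is less than $XV/K$ because $X\ge D^2$. Hence
$$
\#\{t\in\Omega:q\mid L_r(t)\}=\bigl(1+O(1/K)\bigr)TV/q.
$$
The case $q=1$ gives $\#\Omega\ge T(\log T)^{-K}$. For $t$ chosen uniformly in $\Omega$ we obtain
\begin{equation}\label{eprob}
\mathbb P\bigl(p\mid L_r(t)\bigr)=\frac{1+O(1/K)}p\qquad(z\le p\le H).
\end{equation}

\subsection{Proof of Theorem~\ref{thsieve}}

We show that each of four events is unlikely.

(a) \emph{$L_r(t)$ has a prime factor above $H$.} By \eqref{eprob} and Mertens' theorem, the mean of $\sum_{p\le H,\ p\mid L_r(t)}\log p$ is $(1+O(1/K))\log T$. But $\log L_r(t)\le(1+1/K)\log T$. So the probability of this event, multiplied by $\log H$, is $O(K^{-1}\log T)$. The probability is therefore $O(1/K)$.

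(b) \emph{$L_r(t)$ has more than $(\log K)^2$ distinct prime factors up to $H$.} The mean number of such factors is $\ll\sum_{z\le p\le H}1/p\ll\log K$. So the probability is $O(1/\log K)$.

(c) \emph{Some $p\le H$ dividing $L_r(t)$ has $|\lambda_g(p)|<1/K$ for some $g\in\cG$.} By \eqref{eprob} and \eqref{estlog}, the probability is $O(K^{-1}\log K)$.

(d) \emph{$L_r(t)$ is not square-free.} This happens for at most
$$
\sum_{z\le p\le T^{3/4}}\Bigl(\frac T{p^2}+1\Bigr)\ll\frac Tz+T^{3/4}
$$
elements of $\Omega$. For large $T$ the probability is below $1/K$.

For large $K$ the four probabilities add up to less than $\delta$. If none of the events occurs, $L_r(t)$ is a product of at most $(\log K)^2$ distinct primes, each with $1/K\le|\lambda_g(p)|\le2$ for all $g\in\cG$. This gives \eqref{egood}. \qed

\subsection{Avoiding a thin set of primes}

We shall also use a much simpler sieve.

\begin{lemma}\label{lthin}
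Let $\cZ$ be a set of primes with $\sum_{p\in\cZ}1/p<\infty$, and let $w$ be large in terms of $\cZ$ and $n$. Consider $n$ linear forms whose leading coefficients have no prime factor above $w$. Then, for a set of $t$ of lower density at least $1/2$, none of their values is divisible by a prime $p>w$ from $\cZ$, or by the square of a prime $p>w$.
\end{lemma}

\begin{proof}
For $t\le T$ only primes $p\ll T$ matter, and there are $o(T)$ of them. So the number of $t\le T$ to be excluded is at most
$$
nT\Bigl(\sum_{p>w,\ p\in\cZ}\frac1p+\sum_{p>w}\frac1{p^2}\Bigr)+o(T).\qedhere
$$
\end{proof}

\section{Typical values along linear forms}\label{stypical}

For Theorem~\ref{thsigns} we need a variant of the Erd\H os--Kac theorems of Luca, Radziwi\l\l\ and Shparlinski \cite{LRS} and of Klurman and Mangerel \cite{KM}. Since we allow general linear forms, and several modular forms at the same argument, we give the proof.

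\begin{theorem}\label{thtypical}
Let $\cR$ be a finite set with at least two elements. For each $r\in\cR$ let $\cG_r$ be a non-empty finite set of pairwise inequivalent non-CM primitive forms. Let $\prec$ be a total order on the pairs $(r,g)$ with $g\in\cG_r$. Then there exists $w_1$ with the following property. If $\Sigma$ contains all primes up to $w_1$, if $(L_r)_{r\in\cR}$ is $\Sigma$-regular, and if $\eta>0$, then the integers $t$ with
\begin{equation}\label{eorder}
0<|\lambda_g(L_r(t))|<\eta\,|\lambda_{g'}(L_{r'}(t))|\quad\text{whenever }(r,g)\prec(r',g')
\end{equation}
form a set of positive lower density.
\end{theorem}

\begin{proof}
Choose $t$ uniformly in $\{1,\ldots,T\}$, where $T\to\infty$. Put
$$
\cL=\log\log T,\qquad z=T^{\cL^{-1/4}},\qquad\phi(u)=\log\max(|u|,\cL^{-2}),
$$
$$
S_{r,g}=\sum_{p\le z,\ p\mid L_r(t)}\phi(\lambda_g(p)),\qquad\mu_j=\int(\log|u|)^j\,d\mu(u).
$$

\emph{Sums over primes.} Let $\sum'$ denote summation over $p\le z$ outside $\Sigma$. We have $\sum'1/p=\cL+O(\log\cL)$. So for continuous $\psi$ of bounded variation, \eqref{estlog} and integration by parts give
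\begin{equation}\label{ebv}
{\sum}'\,\frac{\psi(\lambda_g(p))}p=\cL\int\psi\,d\mu+O\bigl((\sup|\psi|+\operatorname{Var}\psi)\log\cL\bigr).
\end{equation}
Since $\int\phi\,d\mu=\mu_1+O(\cL^{-2})$, it follows that
\begin{equation}\label{emean}
{\sum}'\,\frac{\phi(\lambda_g(p))}p=\mu_1\cL+o(\sqrt\cL),\qquad
{\sum}'\,\frac{\phi(\lambda_g(p))^2}p=(\mu_2+o(1))\cL.
\end{equation}
For inequivalent $g,g'$ we also have
\begin{equation}\label{ecov}
{\sum}'\,\frac{\phi(\lambda_g(p))\phi(\lambda_{g'}(p))}p=(\mu_1^2+o(1))\cL.
\end{equation}
To see this, fix $\delta\in(0,1)$ and replace $\phi$ by $\phi_\delta(u)=\log\max(|u|,\delta)$. By \eqref{ejoint} the sum becomes $((\int\phi_\delta\,d\mu)^2+o(1))\cL$. By the Cauchy--Schwarz inequality and \eqref{ebv} with $\psi=(\phi-\phi_\delta)^2$, the replacement changes the sum by
$$
\ll\cL\Bigl(\int_{-\delta}^\delta(\log|u|)^2\,d\mu(u)+o(1)\Bigr)^{1/2}.
$$
Letting $\delta\to0$ gives \eqref{ecov}.

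\emph{The limit law.} We claim that the vector with coordinates $(S_{r,g}-\mu_1\cL)/\sqrt\cL$ tends in distribution to a centred Gaussian vector $(G_{r,g})$. The covariance of $G_{r,g}$ and $G_{r',g'}$ is $0$ if $r\ne r'$, is $\mu_1^2$ if $r=r'$ and $g\ne g'$, and is $\mu_2$ if the two pairs coincide.

For $p\notin\Sigma$ take independent random variables $X_p$, equal to each $r\in\cR$ with probability $1/p$ and to a dummy symbol otherwise. We model the event $p\mid L_r(t)$ by the event $X_p=r$. By regularity, any intersection of such events has the same probability in both settings, up to $O(1/T)$. Since $z=T^{o(1)}$, each fixed mixed moment of our vector differs by $o(1)$ from that of the model.

In the model, the means and covariances have the stated limits by \eqref{emean} and \eqref{ecov}; the terms in $1/p^2$ are negligible. By independence, the cumulants of order $j\ge3$ are $O((\log\cL)^j\cL^{1-j/2})=o(1)$. The claim follows by the method of moments.

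As $\mu_2>\mu_1^2$, the covariance matrix is positive definite. Hence the open event
$$
G_{r,g}+1<G_{r',g'}\quad\text{whenever }(r,g)\prec(r',g')
$$
has a probability $c>0$, which does not depend on $\Sigma$ or on the linear forms.

\emph{Conclusion.} Discard $t$ if some $L_r(t)$ is not square-free, or has a prime factor with $|\lambda_g(p)|<\cL^{-2}$ for some $g\in\cG_r$. All prime factors of $L_r(t)$ exceed $w_1$. Counting as in Lemma~\ref{lthin} and using \eqref{estlog}, we find that the proportion discarded is at most $O((\log w_1)^{-1/3})+o(1)$. The implied constant depends only on $\cR$ and the $\cG_r$, so we can choose $w_1$ to make this less than $c/2$.

For the remaining $t$, each $L_r(t)$ has $O(\cL^{1/4})$ prime factors above $z$, and
$$
\log|\lambda_g(L_r(t))|=S_{r,g}+O(\cL^{1/4}\log\cL).
$$
So for a proportion at least $c/2-o(1)$ of all $t\le T$, these logarithms increase along $\prec$ with gaps at least $\frac12\sqrt\cL$. This implies \eqref{eorder} for large $T$.
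\end{proof}

\section{A grid of linear forms}\label{sgrid}

Let $M\ge2$ and $E=\{1,\ldots,M\}^k$. A \textsl{row of direction $i$} is a set of $M$ points of $E$ which differ only in the $i$th coordinate. We write $r_i(e)$ for the row of direction $i$ through $e$. The set $\cR$ of all rows has
$$
K=kM^{k-1}
$$
elements.

\subsection{Random labels}

\begin{lemma}\label{llabels}
Let $\cA$ be a set with $q$ elements, and let $M>2kq^k\log(q+1)$. There exist labels $a_{e,i}\in\cA$, for $e\in E$ and $1\le i\le k$, with the following property. Suppose that some rows are coloured with elements of $\cA$, and that at least half of the points have all their $k$ rows coloured. Then there is a point $e$ such that $r_i(e)$ has colour $a_{e,i}$ for every $i$.
\end{lemma}

\begin{proof}
Choose the labels independently and uniformly. For a given colouring of the stated kind, the probability that no point is suitable is at most $(1-q^{-k})^{M^k/2}$. There are at most $(q+1)^K$ colourings, and
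$$
(q+1)^{kM^{k-1}}\exp\Bigl(-\frac{M^k}{2q^k}\Bigr)<1.\qedhere
$$
\end{proof}

\subsection{The congruences}

From here to the end of Section~\ref{sproof}, the $F_i$ and $\nu_i$ are as in Theorem~\ref{thmain}. Lemma~\ref{lreduce} provides sets $\cG_i$, non-zero numbers $\gamma_{i,g}$ and a common modulus $W_0$ with
\begin{equation}\label{ereduce}
\lambda_{F_i}(\nu_in)=\sum_{g\in\cG_i}\gamma_{i,g}\lambda_g(n)\qquad(n\equiv1\bmod W_0).
\end{equation}
We fix one form $f_i\in\cG_i$. If $F_i$ is primitive, one may take $\cG_i=\{F_i\}$.

\begin{proposition}\label{pgrid}
Let a number $w^*$ and non-empty open sets $J_{e,i}\subset\R$ be given, for $e\in E$ and $1\le i\le k$. Then there exist
\begin{itemize}
\item a finite set of primes $\Sigma$ containing all $p\le w^*$, and a $\Sigma$-regular family $(L_r)_{r\in\cR}$;
\item linear forms $m_e(t)$, for $e\in E$;
\item real numbers $\alpha_{e,i}(g)$, for $g\in\cG_i$, and non-zero real numbers $\rho_r$,
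\end{itemize}
such that for all $e$, all $i$ and $r=r_i(e)$ we have
\begin{equation}\label{egrid}
\lambda_{F_i}(m_e(t)+\nu_i)=\sum_{g\in\cG_i}\alpha_{e,i}(g)\lambda_g(L_r(t))\qquad(t=0,1,2,\ldots)
\end{equation}
and
\begin{equation}\label{exi}
\xi_{e,i}:=\alpha_{e,i}(f_i)/\rho_r\in J_{e,i}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} Put $\Lambda=M\max_j\nu_j$. For $e=(e_1,\ldots,e_k)$ and $r=r_i(e)$ set
$$
u_e=\sum_je_j\Lambda^j,\qquad v_e=\sum_j\nu_je_j\Lambda^j,\qquad
\beta_r=\nu_iu_e-v_e=\sum_{j\ne i}(\nu_i-\nu_j)e_j\Lambda^j.
$$
The last expression depends only on $r$. A sum $\sum c_j\Lambda^j$ with integers $|c_j|<\Lambda$ vanishes only if all $c_j$ do. Hence the $u_e$ are distinct, and $\beta_r\ne\beta_{r'}$ for distinct rows of the same direction.

Let $\cZ$ be the set of primes at which some $\lambda_{f_i}$ vanishes. Choose an integer $w$ so large that Lemma~\ref{lthin} applies to $\cZ$ and $M^k$ forms. We also require $w$ to exceed $K$, $W_0$, all $\nu_i$, all $u_e$, all $|\beta_r-\beta_{r'}|$, and the exceptional primes of Lemma~\ref{lratio} for $f_1,\ldots,f_k$. Put $W=(w!)^2$. Then $w!$ divides each $W/\nu_i$.

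\emph{Step 2: denominators.} For a positive integer $h$ put
$$
d_e=1+hWu_e.
$$
Each $d_e$ is coprime to $hW$, so its prime factors exceed $w$. A common prime factor of $d_e$ and $d_{e'}$ would divide $u_e-u_{e'}$. Therefore the $d_e$ are pairwise coprime.

The integers with fewer than $k$ prime factors have density zero. Using Lemma~\ref{lthin}, we may thus fix $h$ so that every $d_e$ is square-free, has no prime factor in $\cZ$, and has at least $k$ prime factors. Select distinct prime factors $p_{e,1},\ldots,p_{e,k}$ of $d_e$. By Lemma~\ref{lratio} there are exponents $\ell_{e,i}\ge1$ with
\begin{equation}\label{eexp}
\frac{\lambda_{f_i}(p^\ell)}{\lambda_{f_i}(p^{\ell+1})\,\lambda_{f_i}(d_e/p)}\in J_{e,i}\qquad(p=p_{e,i},\ \ell=\ell_{e,i}).
\end{equation}

For a row $r$ of direction $i$, and an integer $n$ to be chosen, put
$$
b_r=\nu_i+hW\beta_r,\qquad m_e=\frac{n-hWv_e}{d_e}.
$$
The $b_r$ are distinct: for parallel rows by Step~1, and otherwise because they differ modulo $W$. The definitions give the key identity
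\begin{equation}\label{ekey}
d_e(m_e+\nu_i)=n+b_r\qquad(r=r_i(e)).
\end{equation}

\emph{Step 3: the progression.} Let $\Sigma$ consist of all primes up to some bound which exceeds $w^*$, $w$, all $d_e$ and all $|b_r-b_{r'}|$. We impose three conditions on $n$.
\begin{enumerate}
\item[(i)] $W$ divides $n$.
\item[(ii)] Each $m_e$ is an integer. It satisfies $m_e+\nu_i\equiv p_{e,i}^{\ell_{e,i}}\bmod p_{e,i}^{\ell_{e,i}+1}$ for $1\le i\le k$, and it is divisible by all other prime factors of $d_e$.
\item[(iii)] Modulo each $p\in\Sigma$ not dividing $W\prod_ed_e$, the integer $n$ lies in a fixed class different from all the $-b_r$. Such a class exists because $p>K$.
\end{enumerate}
For a given $e$, condition (ii) prescribes one class for $n$ modulo $d_e^2\prod_ip_{e,i}^{\ell_{e,i}}$. All the moduli are pairwise coprime. Their product $Q$ has $\Sigma$ as its set of prime factors, and the conditions define one class modulo $Q$. Write $n=Qt+n_0$, with $n_0>\max_ehWv_e$. Then each $m_e=m_e(t)$ is a linear form. By (i), its values are divisible by $W$.

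\emph{Step 4: factorization.} Let $r$ have direction $i$. We find the contribution of each $p\in\Sigma$ to $n+b_r$.
\begin{itemize}
\item The primes $p\le w$ contribute exactly $\nu_i$, because $n+b_r\equiv\nu_i\bmod W$.
\item If $e\in r$, the primes dividing $d_e$ contribute exactly $d_ep_{e,i}^{\ell_{e,i}}$. This follows from \eqref{ekey} and (ii). Indeed, modulo a prime factor of $d_e$ other than $p_{e,i}$, the number $m_e+\nu_i$ is congruent to $\nu_i$ or to some $\nu_i-\nu_j$ with $j\ne i$, and so is non-zero.
\item If $e\notin r$, the primes dividing $d_e$ contribute nothing. Such a prime divides $n+b_{r'}$, where $r'=r_i(e)\ne r$, but it does not divide $b_r-b_{r'}=hW(\beta_r-\beta_{r'})$.
\item The other primes of $\Sigma$ contribute nothing, by (iii).
\end{itemize}
Consequently
$$
n+b_r=\nu_iC_rL_r(t),\qquad C_r=\prod_{e\in r}d_ep_{e,i}^{\ell_{e,i}},
$$
where $L_r$ is a linear form with no root modulo any prime of $\Sigma$. A prime outside $\Sigma$ divides neither $Q$ nor any difference $b_r-b_{r'}$ with $r\ne r'$. So the family $(L_r)$ is $\Sigma$-regular.

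For $e\in r$, identity \eqref{ekey} becomes $m_e+\nu_i=\nu_i(C_r/d_e)L_r(t)$. Here $C_r/d_e$ and $L_r(t)$ are coprime, and their product is $1$ modulo $W_0$ because $W\mid m_e$. So \eqref{ereduce} gives \eqref{egrid} with
$$
\alpha_{e,i}(g)=\gamma_{i,g}\lambda_g(C_r/d_e).
$$
Finally put $\rho_r=\gamma_{i,f_i}\lambda_{f_i}(C_r)$, which is non-zero by Step~2 and Lemma~\ref{lratio}. In the quotient $\alpha_{e,i}(f_i)/\rho_r$ the factors coming from the other points of $r$ cancel. What remains is the number in \eqref{eexp}.
\end{proof}

\section{Proof of Theorems~\ref{thmain} and~\ref{thsigns}}\label{sproof}

\subsection{Signs and orderings}

We begin with Theorem~\ref{thsigns}, which is the simpler of the two. Take $\cA=\{\pm1\}$ and $M>2^{k+1}k\log3$, and fix labels $a_{e,i}$ as in Lemma~\ref{llabels}.

Attach the set $\cG_i$ to each row of direction $i$. Order the pairs $(r,g)$ so that the direction of $r$ never decreases, and so that $(r,f_i)$ comes last among the pairs with a given row $r$ of direction $i$. Theorem~\ref{thtypical} provides $w_1$. Apply Proposition~\ref{pgrid} with $w^*=w_1$ and
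$$
J_{e,i}=\{\xi\in\R:\epsilon_ia_{e,i}\xi>0\}.
$$
In particular, all $\alpha_{e,i}(f_i)$ are non-zero.

Let $\eta$ be small in terms of $R$ and the numbers $\alpha_{e,i}(g)$, and let $t$ satisfy \eqref{eorder}. Then the term $g=f_i$ dominates in \eqref{egrid}, so that
\begin{equation}\label{edom}
\frac12\le\frac{\lambda_{F_i}(m_e(t)+\nu_i)}{\xi_{e,i}\,\rho_r\lambda_{f_i}(L_r(t))}\le2\qquad(r=r_i(e)).
\end{equation}
By \eqref{edom} and \eqref{eorder}, every $m_e(t)$ satisfies the second line of \eqref{esigns}.

Colour each row $r$ of direction $i$ with the sign of $\rho_r\lambda_{f_i}(L_r(t))$. Lemma~\ref{llabels} gives a point $e$, depending on $t$, whose rows have the colours $a_{e,i}$. Since $\xi_{e,i}$ has sign $\epsilon_ia_{e,i}$, we see from \eqref{edom} that $m_e(t)$ also satisfies the first line of \eqref{esigns}.

For all large $T$ there are $\gg T$ integers $t\le T$ satisfying \eqref{eorder}. One point $e$ serves for a proportion at least $M^{-k}$ of them. This gives $\gg T$ distinct solutions $m\ll T$, and proves Theorem~\ref{thsigns}. \qed

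\subsection{The grid for Theorem~\ref{thmain}}

Put $\eta=\eps/8$, $B=(\log K)^3$ and
$$
\cA=\{\pm\exp(j\eta):j\in\mathbb Z,\ |j|\eta\le B+2\}.
$$
As $K=kM^{k-1}$, we have $\#\cA\ll_{k,\eps}(\log M)^3$. So Lemma~\ref{llabels} applies for all large $M$. Fix such an $M$, large enough that Theorem~\ref{thsieve} applies with $\cG=\bigcup_i\cG_i$ and $\delta=1/(4k)$. Fix the labels $a_{e,i}$, and apply Proposition~\ref{pgrid} with $w^*=w_0$ and
$$
J_{e,i}=\{\xi\in\R:\exp(-\eta)<a_{e,i}\xi<\exp(\eta)\}.
$$
None of these choices depends on $Y$, on the $y_i$ or on $x$. The same will be true of $C_1,C_2,C_3$ and of the implied constants below.

\subsection{Moving to the target}

Put $X=C_1Y$ with $C_1$ large. Apply Lemma~\ref{lscale} to the rows one after another, forbidding the primes of $\Sigma$ and those already used. We obtain pairwise coprime square-free integers $U_r$ such that, for $r$ of direction $i$,
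\begin{equation}\label{eU}
\frac14\le\Bigl|\frac{\rho_r\lambda_{f_i}(U_r)}{y_i}\Bigr|\le1,\qquad|\lambda_g(U_r)|\le\frac1X\quad(g\in\cG_i,\ g\ne f_i).
\end{equation}
Let $\Sigma'$ be the union of $\Sigma$ and the set of their prime factors. It contains no prime above $(\log X)^2$, and
$$
U:=\prod_rU_r^2\le Y^{C_2\log\log Y}.
$$

Choose $0\le t_0<U$ with $L_r(t_0)\equiv U_r\bmod U_r^2$ for all $r$. Write
$$
t=Ut'+t_0,\qquad L_r(t)=U_rL'_r(t').
$$
Then $L'_r(t')\equiv1\bmod U_r$. A prime factor of $U_r$ divides no $L_{r'}(t)$ with $r'\ne r$, because the roots are distinct. It follows that the family $(L'_r)$ is $\Sigma'$-regular.

Choose $C_3$ with $m_e(t)\le C_3t$ and $L_r(t)\le C_3t$ for all $t\ge1$, and put
$$
T=\lfloor x/(2C_3U)\rfloor.
$$
For $1\le t'\le T$, all $m_e(t)$ and $L'_r(t')$ are at most $x$. If $C$ is large, the hypothesis $x\ge Y^{C\log\log Y}$ gives $T\ge\max(T_0,X)$ and $x\le T^{1+1/K}$. So Theorem~\ref{thsieve} applies to $(L'_r)$ and provides a set $\Omega$.

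\subsection{Conclusion}

For $t'\in\Omega$, call a row $r$ \textsl{good} if $L'_r(t')$ satisfies the bounds \eqref{egood}. A given point has all its rows good for at least three quarters of the $t'\in\Omega$. By Markov's inequality, for at least half of the $t'\in\Omega$, at least half of the points have all their rows good. Fix such a $t'$.

For a good row $r$ of direction $i$, put
$$
Z_r=\frac{\rho_r\lambda_{f_i}(L_r(t))}{y_i}=\frac{\rho_r\lambda_{f_i}(U_r)}{y_i}\,\lambda_{f_i}(L'_r(t')).
$$
By \eqref{eU} and \eqref{egood}, we have $\bigl|\log|Z_r|\bigr|\le B+2$. We may therefore colour $r$ with some $a\in\cA$ such that $\exp(-\eta)\le Z_r/a\le\exp(\eta)$. The other rows stay uncoloured. By Lemma~\ref{llabels} there is a point $e$ such that, for each $i$, the row $r=r_i(e)$ is good and has colour $a_{e,i}$.

Consider \eqref{egrid} at this point. The term $g=f_i$ equals
$$
\xi_{e,i}Z_ry_i=(a_{e,i}\xi_{e,i})\,(Z_r/a_{e,i})\,y_i.
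$$
It differs from $y_i$ by less than $(\exp(2\eta)-1)|y_i|\le\eps|y_i|/2$. By \eqref{eU} and \eqref{egood}, the other terms contribute at most
$$
\frac{\exp(B)}{C_1Y}\sum_{g\ne f_i}|\alpha_{e,i}(g)|\le\frac\eps{2Y}\le\frac{\eps|y_i|}2,
$$
provided $C_1$ was taken large enough. So $m=m_e(t)$ satisfies \eqref{eapprox}.

One point $e$ serves for at least $\#\Omega/(2M^k)$ values of $t'$, and these give distinct integers $m\le x$. The number of solutions is thus
$$
\gg\frac T{(\log T)^K}\gg\frac x{Y^{C_2\log\log Y}(\log x)^K}.
$$
Increasing $C$ if necessary, we obtain the stated count. Finally, the vectors with no zero coordinate are dense in $\R^k$ and $\eps$ is arbitrary, so the first assertion of Theorem~\ref{thmain} follows too. \qed

\section{Proof of Theorem~\ref{thcrit}}\label{scrit}

Each of (C) and (D) clearly implies (B). Conversely, suppose that $a_f(\nu+j)\ne0$ for $1\le j\le k$. Then Theorem~\ref{thmain} with $\nu_i=\nu+i$ gives (C). Theorem~\ref{thsigns} with $\nu_i=\nu+\sigma(i)$ and $R=2$ gives (D).

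The equivalence of (A) and (B) is proved in \cite[Section~6]{BDGL} for square-free level. We adapt that argument.

Assume (B). If $p^\ell\le k/2$, then any $k$ consecutive integers include one which is exactly divisible by $p^\ell$. Hence $a_f(p^\ell)\ne0$, and by multiplicativity $a_f(n)\ne0$ for $n\le k/2$. If $p\le k$, the block contains a multiple of $p$, which rules out $p^2\mid N$. This is (A).

Assume (A). For each $p\le k$ there is $\ell_p$ with $p^{\ell_p}>k$ and $a_f(p^{\ell_p})\ne0$. For $p\mid N$ this holds because $p^2\nmid N$. For $p\nmid N$ it holds because, by \eqref{esin}, two successive values $\lambda_f(p^\ell)$ cannot both vanish. Put $c=\lceil k/2\rceil$, take $w>k$ large, and restrict $m$ by
$$
m+c\equiv p^{\ell_p}\bmod p^{\ell_p+1}\quad(p\le k),\qquad m\equiv0\bmod p\quad(k<p\le w).
$$
Let $1\le j\le k$. If $p\le k$ and $j\ne c$, the exact power of $p$ in $m+j$ is the one in $j-c$, and so is at most $k/2$. No prime in $(k,w]$ divides $m+j$. By Lemma~\ref{lthin}, we may choose $m$ in this progression so that every prime $p>w$ dividing some $m+j$ divides it only once and has $a_f(p)\ne0$. Then $a_f$ is non-zero at every prime power exactly dividing some $m+j$, and (B) follows. \qed

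\end{document}
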